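\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\val}{\mathfrak v}
\newcommand{\bb}{\mathfrak b}
\newcommand{\DD}{\mathfrak D}
\newcommand{\Fix}{\operatorname{Fix}}

\title[Franks' dichotomy and generic semisimplicity]{Franks' dichotomy for all generically semisimple symplectic manifolds, Hofer--Zehnder conjecture, and rational virtual counts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
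We prove the homological Hofer--Zehnder conjecture for every closed symplectic manifold whose big quantum cohomology, defined by the ordinary Gromov--Witten invariants, is generically semisimple. No monotonicity, semipositivity or quotient presentation is assumed. The result covers every smooth projective variety with a torus action with isolated fixed points, in every K\"ahler class. The proof reduces rational virtual counts modulo a large prime below a fixed energy. It uses neither equivariant Floer homology nor a Smith inequality.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Main result}

Franks \cite{Fr92,Fr96} showed that an area-preserving diffeomorphism of $S^2$ with three periodic points has infinitely many. The extensions of this theorem to higher dimensions recalled below combine semisimplicity of a quantum ring with a second assumption, which makes Floer theory available in positive characteristic. We show that generic semisimplicity of the usual quantum cohomology is enough.

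\begin{thma}\label{main}
Let $(X,\omega)$ be a closed connected symplectic manifold with generically semisimple big quantum cohomology. Let $\phi$ be a Hamiltonian diffeomorphism of $X$ with isolated fixed points. If
\[
N(\phi):=\sum_{x\in\Fix(\phi)}\dim_\Q HF^{\rm loc}(\phi,x;\Q)>\dim_\Q H_*(X;\Q),
\]
then $\phi$ has a point of minimal period $p$ for every sufficiently large prime $p$.
\end{thma}

Here $HF^{\rm loc}$ is local Floer homology, so a nondegenerate fixed point contributes $1$ to $N(\phi)$. The hypothesis on $X$ is recalled in Definition \ref{def:ss}. It depends only on the deformation class of $\omega$. Theorem \ref{main} settles, for all such manifolds, the homological form of a conjecture from \cite[p.~263]{HZ}.

\begin{conj}[Hofer--Zehnder, homological form]\label{conj}
On any closed symplectic manifold $X$, a Hamiltonian diffeomorphism with $N(\phi)>\dim H_*(X;\Q)$ has infinitely many periodic points.
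\end{conj}

Shelukhin \cite{She} proved this for monotone manifolds with semisimple quantum homology; see \cite{CGG} for another approach. Atallah--Lou \cite{AL} weakened monotonicity to semipositivity. Bai--Xu \cite{BX23} treated all toric manifolds, using vortices and a generic bulk deformation. Bai--Shelukhin--Wilkins--Xu \cite{BSWX} remark that Shelukhin's method adapts to any manifold for which the \emph{integral} quantum ring of \cite{BX26} is semisimple. That ring is built from counts which in general differ from Gromov--Witten invariants, so computations of quantum cohomology do not directly apply to it. They do apply to Theorem \ref{main}.

\begin{cor}\label{cor}
Conjecture \ref{conj} holds for every K\"ahler form on a smooth complex projective variety that has a $\mathbb C^*$-action with isolated fixed points.
\end{cor}

This contains the main theorem of \cite{BX23}. It also covers flag varieties, smooth projective spherical varieties and Hilbert schemes of points on toric surfaces. More examples, often without any symmetry, come from blowing up generically semisimple centers and from projective bundles \cite{Bay,Iri23,IK}.

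The proof has two ingredients.
\begin{enumerate}
\item \textbf{Free loop rotation.} Below a fixed energy, $\Z/p$ acts freely on the non-local Floer trajectories of $\phi^p$. Their counts are therefore divisible by $p$.
\item \textbf{An exchange relation.} The action of the diagonal class on a pair of Floer chains is symmetric in the two outputs, up to a homotopy of bounded energy.
\end{enumerate}

\subsection{Integral counts vs.\ rational counts}

Multiply covered spheres put denominators into virtual counts. In general every prime may occur, so the rational Floer complex cannot be reduced modulo $p$. This is the reason for the vortices in \cite{BX23} and for the integral perturbation scheme in \cite{BX26}.

However, the prime $p$ enters only through curves with a symmetry of order $p$, and the energy of such a curve grows linearly in $p$. Our argument uses only curves of energy below a number $E$ that is chosen \emph{before} $p$. In that range the rational theory can be reduced modulo $p$.

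\subsection{Outline of the proof}

Suppose that $\Fix(\phi^p)=\Fix(\phi)$ for a large prime $p$. Theorem \ref{thm:vanish} shows that, modulo $p$ and below energy $E$, the Floer complex of $\phi^p$ reduces to a free module of rank $N(\phi)$ with zero differential. Theorem \ref{thm:exchange} makes it a module over quantum cohomology that satisfies the exchange relation. In the semisimple case this relation allows at most one dimension for each primitive idempotent (Lemma \ref{lem:rank}). Hence $N(\phi)\le\dim H_*(X;\Q)$. The Nullstellensatz supplies a value of $E$ that works for all large $p$ at once.

Corollary \ref{cor} then follows from the next statement, which is a short consequence of Iritani's shift operators \cite{Iri17}. We include a proof for completeness and claim no novelty for it.

\begin{thma}\label{thm:torus}
A smooth complex projective variety with a $\mathbb C^*$-action with isolated fixed points has generically semisimple big quantum cohomology.
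\end{thma}

Several ideas are borrowed. Playing prime iteration against semisimplicity, and passing from characteristic zero to large primes, are due to Shelukhin \cite{She}, who builds on Entov--Polterovich \cite{EP}. Generic bulk deformations were brought into Hamiltonian Floer theory in \cite{Ush,FOOO19} and into this problem in \cite{BX23}. Cancelling trajectories by a free action is a finite analogue of the use of the circle action in \cite{FO}.

\subsection{Outlook}

We do not prove Conjecture \ref{conj} in general. Without semisimplicity the exchange relation does not bound the rank. Unlike \cite{She}, we count fixed points only in characteristic zero. We also take the standard virtual construction of bulk-deformed Floer theory as given. What we use from it is stated in Theorem \ref{thm:package}.

\subsection{Outline of the paper}

\begin{itemize}
\item Sections \ref{sec:geom} and \ref{sec:alg} contain geometric and algebraic preliminaries.
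\item Section \ref{sec:floer} recalls the Floer package and controls its denominators.
\item Section \ref{sec:local} computes the differential of a prime iterate.
\item Section \ref{sec:exchange} proves the exchange relation.
\item Sections \ref{sec:proof} and \ref{sec:torus} prove Theorems \ref{main} and \ref{thm:torus}.
\end{itemize}

\section{Geometric preliminaries}\label{sec:geom}

\subsection{Big quantum cohomology}

For a commutative ring $R$, let $\Lambda_R$ be the ring of series $\sum c_iT^{e_i}$ with $c_i\in R$ and real exponents $e_i\to\infty$. The valuation $\val$ is the least exponent that occurs. For a vector or a matrix, $\val$ is the minimum over the entries. A rational number is \emph{$p$-integral} if it lies in $\Z_{(p)}$.

Choose a homogeneous basis $a_1=1,a_2,\dots,a_r$ of $H^{\rm ev}(X;\Q)$. By Thom's theorem we may assume that each $a_i$ is Poincar\'e dual to a smooth map $Z_i\to X$ from a closed oriented manifold. Put $g_{ij}=\int_Xa_ia_j$, with inverse matrix $g^{ij}$. For a formal parameter $t=\sum t_ia_i$, the big quantum product has structure constants
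\[
m_{ij}^k(t)=\sum_{A,\ell,l}\frac{T^{\omega(A)}}{\ell!}\,
\langle a_i,a_j,a_l,t,\dots,t\rangle_{0,\ell+3,A}\;g^{lk}.
\]
These do not depend on $t_1$. The \emph{discriminant} $\DD$ is the determinant of the matrix whose $(i,j)$ entry is the trace of multiplication by $a_i*a_j$. It is a polynomial in the $m_{ij}^k$ with integer coefficients.

\begin{defn}\label{def:ss}
The big quantum cohomology is \emph{generically semisimple} if $\DD(t)\ne0$.
\end{defn}

By the divisor equation, $T^{\omega(A)}$ always comes with the factor $e^{t\cdot A}$, which determines $A$ modulo torsion. So the condition is unchanged if we use Novikov variables $Q^A$. In particular it depends only on the Gromov--Witten invariants.

From now until the end of Section \ref{sec:proof} we assume generic semisimplicity.

\begin{lemma}\label{lem:bulk}
There are $\lambda_2,\dots,\lambda_r>0$ such that $\bb=\sum_{i\ge2}T^{\lambda_i}a_i$ satisfies $\DD(\bb)\neq0$. Moreover $H^{\rm odd}(X;\Q)=0$, so $r=\dim H_*(X;\Q)$.
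\end{lemma}

\begin{proof}
Take the $\lambda_i$ linearly independent over $\Q$ modulo the $\Q$-span of the periods of $\omega$. Under $t_i=T^{\lambda_i}$, distinct monomials of $\DD(t)$ go to distinct powers of $T$. Hence $\DD(\bb)\ne0$.

The second claim is as in \cite{HMT}. If $a,a'$ are odd, then $a*_\bb a'$ is even and has square zero, so it vanishes. Thus $\int_Xaa'=\int_Xa*_\bb a'=0$, and Poincar\'e duality gives $a=0$.
\end{proof}

Fix such a $\bb$ and one compatible almost complex structure $J$. Choose $\delta>0$ smaller than every $\lambda_i$ and than the area of every nonconstant $J$-holomorphic sphere.

\subsection{Domains and weights}

Write $S^1=\R/\Z$. A \emph{domain} $\mathbf S$ is a connected genus zero Riemann surface $\Sigma$ with labelled cylindrical ends, each an input or an output, together with a form $\mathcal H\in\Omega^1(\Sigma,C^\infty(X))$. Near infinity on each end we require $\mathcal H=K_t\,dt$ for some nondegenerate Hamiltonian $K$. If $R_{\mathcal H}$ is the curvature form of $\mathcal H$, we call $\int_\Sigma\max_X|R_{\mathcal H}|$ the \emph{curvature} of $\mathbf S$. A \emph{homotopy} of domains varies $\mathcal H$ and the complex structure on a compact subset of $\Sigma$. We identify isomorphic domains.

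A \emph{stable curve} on $\mathbf S$ is a solution of $(du-X_{\mathcal H})^{0,1}=0$, together with Floer cylinders broken off at the ends, sphere bubbles, and unordered marked points. Each marked point carries an index $i\geq2$ and a point of $Z_i$ lying over its image. The automorphism group is required to be finite. A \emph{stable trajectory} is defined in the same way, using only Floer cylinders, each taken modulo translation.

The \emph{weight} $w(u)$ is the topological energy of $u$ plus the sum of the $\lambda_i$ over the marked points. It is additive under breaking. Let $w^\circ(u)$ be the part of the weight that comes from spheres and marked points. On a domain of curvature at most $\kappa$, the energy identity gives
\begin{equation}\label{eq:energy}
w(u)\ge w^\circ(u)-\kappa .
\end{equation}
For trajectories this holds with $\kappa=0$.

\begin{lemma}\label{lem:aut}
If a stable curve or trajectory $u$ has an automorphism of prime order $p$, then $w^\circ(u)\ge p\delta$.
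\end{lemma}

\begin{proof}
The automorphism is the identity on $\Sigma$. It is also the identity on each cylinder, since there it is a translation of finite order. Among the spheres on which it is not the identity, choose one closest to the root of its bubble tree. The node attaching this sphere is fixed. So the sphere is preserved, and is rotated with order $p$.

If the map is nonconstant on this sphere, it is a $p$-fold cover and has area at least $p\delta$. Otherwise the sphere has at least three special points, and one of them has a free orbit. Each of these $p$ points is a marked point or the root of a subtree of weight at least $\delta$.
\end{proof}

\section{Algebraic preliminaries}\label{sec:alg}

Let $V$ be a $\Z/2$-graded vector space of dimension $N$ with a homogeneous basis. Define $s$ on $V\otimes V$ by $s(x\otimes y)=\pm\,y\otimes x$, with a sign that depends only on the parities of $x$ and $y$. The choice of signs will not matter.

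\begin{defn}\label{def:exchange}
An \emph{exchange structure} of size $(r,N)$ consists of scalars $m_{ij}^k,g_{ij},g^{ij}$ and even endomorphisms $\rho_1,\dots,\rho_r$ of $V$, subject to the following conditions.
\begin{enumerate}
\item The $m_{ij}^k$ define a commutative associative algebra $A$ with basis $a_1,\dots,a_r$ and unit $a_1$. The matrices $(g_{ij})$ and $(g^{ij})$ are symmetric and inverse to each other, and $g(ab,c)=g(a,bc)$.
\item $\rho_1=1$ and $\rho_i\rho_j=\sum_km_{ij}^k\rho_k$.
\item The operator $\Theta=\sum g^{ij}\rho_i\otimes\rho_j$ satisfies $s\Theta=\Theta$.
\end{enumerate}
\end{defn}

\begin{lemma}\label{lem:rank}
If an exchange structure over a field has $\DD\ne0$, then $N\le r$.
\end{lemma}

\begin{proof}
Pass to the algebraic closure. Nilpotent elements lie in the kernel of the trace form, so $A$ is reduced. It therefore has a basis of orthogonal idempotents $e_1,\dots,e_r$. They are orthogonal for $g$, and so
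\[
\sum g^{ij}a_i\otimes a_j=\sum_l\frac{e_l\otimes e_l}{g(e_l,e_l)}.
\]
Thus $\Theta$ is a nonzero scalar on $e_lV\otimes e_lV$. By (3), homogeneous elements $x,y\in e_lV$ satisfy $x\otimes y=\pm y\otimes x$. Hence $\dim e_lV\le1$. Since $V=\bigoplus_le_lV$, the lemma follows.
\end{proof}

We need a version that tolerates errors and is uniform in the characteristic.

\begin{prop}\label{prop:null}
For $N>r$ there are positive integers $k_0,d$ with the following property. Let $\mathbb K$ be any field and let $C\geq0$. Suppose that $m_{ij}^k,g_{ij},g^{ij},\rho_i$ have entries in $\Lambda_{\mathbb K}$ of valuation at least $-C$. Suppose that they satisfy the equations of Definition \ref{def:exchange} up to errors of valuation at least $E_1$. Then
\[
k_0\,\val(\DD)\ge E_1-dC .
\]
\end{prop}

\begin{proof}
Treat all entries as indeterminates over $\Z$, and write the equations as $f_1=\dots=f_q=0$. Apply Lemma \ref{lem:rank} to the residue field of a prime ideal containing all the $f_j$. It shows that this ideal contains $\DD$. Hence $\DD^{k_0}=\sum h_jf_j$ for some $k_0$ and some integer polynomials $h_j$, of degree at most $d$ say. There are finitely many gradings and sign rules, so one pair $(k_0,d)$ serves for all of them. Now substitute the given entries and take valuations.
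\end{proof}

\section{Hamiltonian Floer theory below a fixed energy}\label{sec:floer}

\subsection{The rational package}

For a nondegenerate Hamiltonian $K$, let $CF(K)$ be the $\Lambda_\Q$-vector space with basis the $1$-periodic orbits of $K$. Grade it by $\Z/2$, so that orbits of Lefschetz index $+1$ are even.

Fix a $C^2$-small Morse function $F$. Fix also three domains on which $\mathcal H=F\beta$, where $\beta$ is a real $1$-form equal to $dt$ on the ends:
\begin{itemize}
\item a plane $\mathbf U$ with one output;
\item a pair of pants $\mathbf P$ with two inputs and one output;
\item a cylinder $\mathbf C$ with two outputs.
\end{itemize}

The next theorem summarizes the chain-level construction of bulk-deformed Floer theory by Kuranishi structures. See \cite{FO,FOOO20} for the complex and the perturbation theory. See \cite[Section 3]{Ush} and \cite{FOOO19} for bulk insertions, products, duality and the isomorphism of \cite{PSS}.

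\begin{thm}\label{thm:package}
Fix a finite list of domains, gluings and homotopies, containing $\mathbf U,\mathbf P,\mathbf C$. Let $\kappa$ bound their curvatures, and those of the fixed domains used in the PSS isomorphism for $F$. Let $E>0$. Count virtually the rigid stable trajectories of weight less than $E+2\kappa$ and the rigid stable curves of weight less than $E+\kappa$, each with the factor $T^{w(u)}$. This gives an odd operator $\partial$ on each $CF(K)$. It also gives, for each domain, an even operator $\Phi_{\mathbf S}$ from the tensor product of the inputs to that of the outputs. The following hold modulo terms of valuation at least $E$.
\begin{enumerate}
\item $\partial^2=0$, and each $\Phi_{\mathbf S}$ is a chain map.
\item Homotopic domains give chain homotopic maps. Relabelling the ends permutes the tensor factors with Koszul signs, up to chain homotopy.
\item Gluing an output of one domain to an input of another gives the composition, up to chain homotopy.
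\item The cylinder with $\mathcal H=K_t\,dt$ gives a map chain homotopic to the identity.
\item There are even cycles $\alpha_1,\dots,\alpha_r\in CF(F)$, the PSS images of the $Z_i$, such that
\[
\Phi_{\mathbf U}-\alpha_1,\qquad
\Phi_{\mathbf P}(\alpha_i,\alpha_j)-\sum_km_{ij}^k(\bb)\alpha_k,\qquad
\Phi_{\mathbf C}-\sum g^{ij}\alpha_i\otimes\alpha_j
\]
are boundaries.
\end{enumerate}
All these operators, cycles, primitives and homotopies have valuation at least $-\kappa$.
\end{thm}

The last sentence is \eqref{eq:energy}. The third formula in (5) is the K\"unneth decomposition of the diagonal, with no odd terms by Lemma \ref{lem:bulk}. Time reversal turns outputs into inputs, so the domains we need are the usual ones for the unit, duality, the product and its associativity. The references keep only contractible orbits. This restriction is not needed when curves are weighted by their topological energy.

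We now make the auxiliary choices in this construction with more care.

\subsection{Denominators}

\begin{prop}\label{prop:integral}
Let $p$ be a prime such that $p\delta>E+2\kappa$ and the $Z_i$ form a basis of $H_*(X;\Z_{(p)})$. Then the choices in Theorem \ref{thm:package} can be made so that all operators, cycles, primitives and homotopies have $p$-integral coefficients. The conditions on $p$ do not involve the Hamiltonians.
\end{prop}

\begin{proof}
The isotropy groups of the Kuranishi charts are subgroups of automorphism groups of stable curves or trajectories. All the curves in question have $w^\circ<E+2\kappa$, by \eqref{eq:energy}. By Lemma \ref{lem:aut}, these groups have order prime to $p$.

The perturbations are multisections, constructed by induction over the moduli spaces and their charts \cite[Sections 3 and 6]{FO}. The construction starts from single-valued local sections and uses the following operations.
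\begin{itemize}
\item Symmetrizing over an isotropy group $\Gamma$. This multiplies the number of branches by $|\Gamma|$.
\item Pulling back, extending, or multiplying by a cutoff function. This leaves the number of branches unchanged.
\item Taking sums, or products over boundary faces. This multiplies the numbers of branches.
\end{itemize}
So every multisection can be written locally with a number $\ell$ of branches that is prime to $p$. A transverse zero of a branch, in a chart with group $\Gamma$, contributes $\pm1/(\ell|\Gamma|)\in\Z_{(p)}$. Thus all virtual counts and virtual chains are $p$-integral.

In (5) one also chooses bounding chains in $X$ and $X\times X$. They join the Gromov--Witten cycles and the diagonal to combinations of the $Z_i$ and the $Z_i\times Z_j$. By the assumption on the $Z_i$, these chains exist over $\Z_{(p)}$.
\end{proof}

\subsection{Free loop rotation}

Suppose that $K_{t+1/p}=K_t$. Then rotation of the $t$ variable gives an action of $\Z/p$ on the moduli spaces of stable trajectories of $K$.

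\begin{prop}\label{prop:free}
Let $p$ be an odd prime as in Proposition \ref{prop:integral}, and let $0<\eta<\min(\delta,E)$. Assume that:
\begin{enumerate}
\item every $1$-periodic orbit of $K$ is fixed by $\Z/p$;
\item every Floer trajectory of energy less than $\eta$ is regular;
\item $\Z/p$ fixes no stable trajectory with weight in $[\eta,E+2\kappa)$.
\end{enumerate}
Then the choices in Proposition \ref{prop:integral} can be made so that, modulo $p$, the operator $\partial$ on $CF(K)$ is the ordinary signed count of trajectories of energy less than $\eta$.
\end{prop}

\begin{proof}
Below weight $\eta$ there are no spheres and no marked points. By (2) we can use zero obstruction spaces there, and no perturbation.

For larger weights we work on the quotient by $\Z/p$. The same is done for the circle action in \cite[Chapter 4]{FO} and \cite[Part 5]{FOOO12}. We argue by induction on the weight. The obstruction spaces along the boundary of a moduli space are prescribed by earlier choices. They are invariant, because the group acts diagonally on broken trajectories. The remaining obstruction spaces are transported from finitely many reference curves. By (3) the action is free. So we can take the reference curves in whole orbits, with neighborhoods so small that the $p$ translates of each are disjoint. We make all choices at one curve in each orbit and rotate them to the others. The resulting Kuranishi structure descends to the quotient, with the same isotropy groups. The orientation descends because $p$ is odd.

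Now construct multisections by the same induction. On a boundary face the product multisection is invariant, so it descends to the quotient. Extend it over the quotient as in Proposition \ref{prop:integral}, and pull it back. Each count of weight at least $\eta$ is then $p$ times a count on the quotient, and the latter lies in $\Z_{(p)}$.

The choices for all other domains extend these boundary data. No symmetry is imposed on them.
\end{proof}

\section{Local Floer theory}\label{sec:local}

\subsection{Trajectories of small energy}

Let $G$ be a Hamiltonian with finitely many $1$-periodic orbits. Choose disjoint tubular neighborhoods of their graphs in $S^1\times X$, and call these the \emph{tubes}. A trajectory is \emph{local} if its graph stays in one tube. The next lemma is standard \cite{GG}. In it, stationary trajectories are allowed.

\begin{lemma}\label{lem:small}
There is $\eta(G)>0$ with the following property. Let $G_\nu\to G$ in $C^\infty$, and let $u_\nu$ be Floer trajectories of $G_\nu$ of energy less than $\eta(G)$. Then their energies tend to zero. Moreover, a subsequence converges to a stationary trajectory of $G$, uniformly on $\R\times S^1$ with all derivatives.
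\end{lemma}

\begin{proof}
Suppose first that the energies tend to zero. Then no bubbling occurs, and every sequence of translates has a subsequence converging locally to a stationary trajectory. There are finitely many of these and $\R$ is connected, so a subsequence of $u_\nu$ converges uniformly.

It follows that there are $\eta(G)>0$ and a neighborhood of $G$ for which all trajectories of energy less than $\eta(G)$ are local. On a tube $\omega$ is exact, so there is a local action functional. The energy of a local trajectory is the difference of the local actions of its two limits. Both limits converge to the orbit of $G$ in that tube. So the energy tends to zero, and the first case applies.
\end{proof}

For a generic small perturbation of $G$, the local trajectories are regular for our fixed $J$ \cite{FHS}. Their signed counts define a finite complex over $\Z$. Its homology is, by definition, the direct sum of the local Floer homologies.

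\subsection{Prime iterates}

Let $H$ generate $\phi$, which has isolated fixed points, and put $H^{(p)}_t=pH_{pt}$. The following is a chain-level form of the persistence theorem of Ginzburg--G\"urel \cite{GG}.

\begin{lemma}\label{lem:iterate}
Suppose that $\Fix(\phi^p)=\Fix(\phi)$, and that no $d\phi_x$ with $x\in\Fix(\phi)$ has a primitive $p$-th root of unity as an eigenvalue. Let $H'$ be a generic Hamiltonian sufficiently close to $H$, and let $K=(H')^{(p)}$. Then $K$ is nondegenerate, and its orbits are the iterates of the orbits of $H'$. Its trajectories of energy less than $\eta(H^{(p)})$ are exactly the $p$-fold covers of the local trajectories of $H'$, and they are regular.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:small}, such a trajectory $u$ is uniformly $C^1$-close to the iterate of an orbit of $H$ through some fixed point $x$. Choose charts along this orbit of $H$ and pull them back to the iterate. Floer's equation becomes
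\[
\partial_su+J(t,u)\partial_tu+Y(t,u)=0,\qquad Y(t,0)=0,
\]
with coefficients of period $1/p$ in $t$. Let $A=J(t,0)\partial_t+D_uY(t,0)$. This is the self-adjoint Hessian of the action. Its kernel is identified with $\ker(d\phi_x^p-1)=\ker(d\phi_x-1)$, so it consists of invariant sections. Thus $A$ is invertible on
\[
W=\Big\{\xi\ \Big|\ \sum_{j=0}^{p-1}\xi(t+j/p)=0\Big\}.
\]
Consequently $D=\partial_s+A:W^{1,2}\to L^2$ is invertible on sections over the cylinder with values in $W$.

The difference $\xi(s,t)=u(s,t+1/p)-u(s,t)$ takes values in $W$. Subtracting the two equations gives
\begin{equation}\label{eq:diff}
|D\xi|\le\epsilon\,(|\xi|+|\partial_t\xi|),
\end{equation}
where $\epsilon\to0$ as $H'\to H$.

If $u$ is stationary, then \eqref{eq:diff} and the invertibility of $A$ give $\xi=0$. So all orbits of $K$ are iterates. The Hessian at such an orbit is invertible on $W$, since it is close to $A$. It is invertible on invariant sections because $H'$ is nondegenerate. Thus $K$ is nondegenerate.

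For general $u$, it follows that $\xi$ decays exponentially. Then \eqref{eq:diff} and the invertibility of $D$ give $\xi=0$, so $u$ covers a local trajectory of $H'$. Conversely, such covers have small energy. Finally, the linearized operator at $u$ splits into two parts. On $W$ it is close to $D$, hence invertible. On invariant sections it is the operator for $H'$, hence onto.
\end{proof}

\subsection{The differential modulo $p$}

\begin{thm}\label{thm:vanish}
Fix $E$ and $\kappa$. Let $p$ be a sufficiently large prime with $\Fix(\phi^p)=\Fix(\phi)$. Then there is a nondegenerate Hamiltonian $K$ to which Proposition \ref{prop:free} applies. With the choices made there, the reduction of $\partial$ modulo $p$ has entries in $\Fp$ with respect to a basis $T^{-a(y)}y$, where $y$ runs over the orbits and $|a(y)|\le1$. The resulting complex of $\Fp$-vector spaces has homology of dimension $N(\phi)$.
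\end{thm}

\begin{proof}
Take $p$ odd and so large that the following hold:
\begin{itemize}
\item Proposition \ref{prop:integral} and Lemma \ref{lem:iterate} apply;
\item $p\,\eta(H)>E+2\kappa$;
\item the finitely generated groups $HF^{\rm loc}(\phi,x;\Z)$ have no $p$-torsion.
\end{itemize}
Choose $0<\eta<\min(\delta,E,\eta(H^{(p)}))$ and let $K=(H')^{(p)}$. For an orbit $y$ of $K$, let $a(y)$ be its local action minus that of the nearby orbit of $H^{(p)}$. Take $H'$ so close to $H$ that $|a(y)|<\min(1,\eta/2)$ for all $y$. Lemma \ref{lem:iterate} gives conditions (1) and (2) of Proposition \ref{prop:free}.

For (3), consider a stable trajectory of weight less than $E+2\kappa$ that is fixed by $\Z/p$. On each of its cylinders, rotation by $1/p$ agrees with some translation in $s$. The $p$-th power of this translation preserves the cylinder with its special points. By stability the translation is zero. So each cylinder is $1/p$-periodic, and the marked points and bubble trees on it come in free orbits. Since $p\delta>E+2\kappa$, there are none.

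The trajectory is therefore the $p$-fold cover of a broken trajectory of $H'$ of energy less than $\eta(H)$. All its pieces are local, and they lie in the same tube. Its weight is a difference $a(y)-a(z)$, which is less than $\eta$. This proves (3).

Modulo $p$, only local trajectories now contribute to $\partial$. A local trajectory from $y$ to $z$ carries the factor $T^{a(y)-a(z)}$, which the change of basis removes. By Lemma \ref{lem:iterate}, what remains is the local complex of $H'$. The orientations agree up to signs of generators, because the additional part of each linearized operator is invertible. By the choice of $p$, the homology of this complex over $\Fp$ has dimension $N(\phi)$.
\end{proof}

\section{The exchange relation}\label{sec:exchange}

\subsection{Domains with uniformly bounded curvature}

A \emph{pattern} is a triple $(\Sigma,\pi,\beta)$ of the following kind.
\begin{itemize}
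\item $\Sigma$ is a connected genus zero Riemann surface with labelled cylindrical ends, divided into $K$-ends and $F$-ends.
\item $\pi:\Sigma\to S^1$ is a smooth map, equal to $t$ near infinity on each $K$-end.
\item $\beta$ is a real $1$-form supported in the interior of $\pi^{-1}(0)$, equal to $dt$ near infinity on each $F$-end.
\end{itemize}
For any nondegenerate $K$, a pattern defines a domain by
\[
\mathcal H=\pi^*(K_t\,dt)+F\beta .
\]
The first term is pulled back from a circle, so it is flat. It also vanishes near the support of $\beta$. Hence the curvature form is $\pm F\,d\beta$. In particular, \emph{the curvature does not depend on $K$}. The domains $\mathbf U,\mathbf P,\mathbf C$ come from patterns with $\pi=0$.

Call a pattern \emph{simple} if there is a punctured disc $B\subset\pi^{-1}(0)$ that contains all $F$-ends and the support of $\beta$. When there are no $F$-ends, we instead require $\beta=0$ and take $B$ empty.

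\begin{lemma}\label{lem:unique}
Two simple patterns with the same labelled ends are homotopic through patterns.
\end{lemma}

\begin{proof}
Identify the two surfaces by an orientation-preserving diffeomorphism that matches the discs and the parametrized ends. The map $\pi_1-\pi_0:\Sigma\to S^1$ vanishes on $B$ and near infinity. In genus zero the loops around the ends generate $H_1(\Sigma)$. So this map lifts to a real function $f$ that vanishes on $B$. On each $K$-end $e$, the function $f$ is eventually equal to an integer $n_e$.

Pull back the first pattern by the Dehn twists $(s,t)\mapsto(s,t+n_e\chi(s))$, where $\chi$ rises from $0$ to $1$ toward infinity on the end $e$. These maps are the identity near infinity, and they make $f$ compactly supported. Now use $\pi_0+\tau f$ and $(1-\tau)\beta_0+\tau\beta_1$ for $\tau\in[0,1]$, together with any path between the two complex structures that is constant near infinity.
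\end{proof}

\subsection{The module structure}

Let $\mathbf M$ be the following simple pattern. The surface is $\R\times S^1$, with a $K$-input and a $K$-output, punctured at $(0,0)$ to make an $F$-input. The map $\pi$ vanishes on a disc around the puncture and on the line $\R\times\{0\}$. Define
\[
\mu_i=\Phi_{\mathbf M}(\alpha_i,\cdot):CF(K)\to CF(K).
\]

\begin{thm}\label{thm:exchange}
There is a finite list of patterns, gluings and homotopies, and there are constants $\kappa$ and $C_0$, all independent of $K$ and $E$, with the following property. The list has curvature at most $\kappa$. When Theorem \ref{thm:package} is applied to it, the $\mu_i$ are chain maps and there are chain homotopies
\begin{equation}\label{eq:rel}
\mu_1\simeq1,\qquad \mu_i\mu_j\simeq\sum_km_{ij}^k(\bb)\mu_k,\qquad
(1-s)\sum g^{ij}\mu_i\otimes\mu_j\simeq0 .
\end{equation}
These statements hold modulo terms of valuation at least $E-C_0$. The maps and homotopies have valuation at least $-C_0$. They are $p$-integral for the choices in Propositions \ref{prop:integral} and \ref{prop:free}.
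\end{thm}

\begin{proof}
Glue $\mathbf U$ to $\mathbf M$. Then $\beta$ has compact support, and we scale it to zero. By Lemma \ref{lem:unique} the result is homotopic to the standard cylinder. Parts (2)--(5) of Theorem \ref{thm:package} give the first relation.

Next, glue two copies of $\mathbf M$ along a $K$-end. The two discs are joined by a segment on which $\pi=0$. After a small homotopy $\pi$ vanishes near this segment, and the pattern is simple. Gluing $\mathbf P$ to the $F$-end of $\mathbf M$ gives another simple pattern with the same ends. Lemma \ref{lem:unique} and Theorem \ref{thm:package} give the second relation.

Finally, glue the two outputs of $\mathbf C$ to the $F$-ends of two copies of $\mathbf M$. This gives a four-punctured sphere $\mathbf S$ with two $K$-inputs and two $K$-outputs. By parts (3) and (5) of Theorem \ref{thm:package},
\[
\Phi_{\mathbf S}\simeq\sum g^{ij}\mu_i\otimes\mu_j .
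\]
Scale $\beta$ to zero, so that the pattern is simple. Exchanging the labels of the two outputs gives another simple pattern with the same ends. By Lemma \ref{lem:unique} the two are homotopic, so $\Phi_{\mathbf S}\simeq s\Phi_{\mathbf S}$.

We have used finitely many patterns and homotopies, chosen without reference to $K$. This gives $\kappa$. Each map in the argument is a sum of composites of a bounded number of maps from Theorem \ref{thm:package}. This gives $C_0$ and the $p$-integrality.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We prove Theorem \ref{main}. By Lemma \ref{lem:bulk}, the hypothesis says that $N:=N(\phi)>r$. Let $k_0,d$ be given by Proposition \ref{prop:null}, and $\kappa,C_0$ by Theorem \ref{thm:exchange}. Put $v_0=\val(\DD(\bb))<\infty$ and $C=2C_0+4$. Choose $E$ so that
\begin{equation}\label{eq:E}
E-C-dC>k_0v_0 .
\end{equation}
In particular $E>v_0$.

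Let $p$ be a prime that is large enough for Theorem \ref{thm:vanish}. Require also that $g_{ij}$, $g^{ij}$ and the finitely many coefficients of the $m_{ij}^k(\bb)$ below $T^E$ are $p$-integral, and that the leading coefficient of $\DD(\bb)$ is a unit of $\Z_{(p)}$. This excludes only finitely many primes.

Suppose that $\phi$ has no point of minimal period $p$, so that $\Fix(\phi^p)=\Fix(\phi)$. Take $K$ and the auxiliary choices from Theorem \ref{thm:vanish}. Apply Theorem \ref{thm:exchange} and reduce everything modulo $p$. Work in the basis $T^{-a(y)}y$. This change of basis lowers valuations by at most $2$ for operators on $CF(K)$, and by at most $4$ for operators on its tensor square.

In this basis the complex is defined over $\Fp$. Let $V$ be its homology, which has dimension $N$. Choose maps $\iota,\varpi,h$ over $\Fp$, with $\iota$ and $\varpi$ even, such that
\[
\varpi\iota=1_V,\qquad \partial\iota=0,\qquad\varpi\partial=0,\qquad 1-\iota\varpi=\partial h+h\partial .
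\]
Put $\rho_i=\varpi\mu_i\iota$, an even endomorphism of $V\otimes\Lambda_{\Fp}$ of valuation at least $-C$. We have
\[
\varpi\mu_i\mu_j\iota-\rho_i\rho_j
=\varpi[\mu_i,\partial]\,h\mu_j\iota+\varpi\mu_ih\,[\partial,\mu_j]\iota ,
\]
and the right side has valuation at least $E-C$.

Now compose the relations \eqref{eq:rel} with $\varpi$ and $\iota$, or with their tensor squares. The homotopy terms disappear. So the $\rho_i$, together with the reductions of $g_{ij}$, $g^{ij}$ and of the $m_{ij}^k(\bb)$ truncated at $T^E$, satisfy Definition \ref{def:exchange} up to errors of valuation at least $E-C$. By the choice of $p$, their discriminant has valuation $v_0$. Proposition \ref{prop:null} gives $k_0v_0\ge E-C-dC$, which contradicts \eqref{eq:E}. \qed

\section{Torus actions and semisimplicity}\label{sec:torus}

\begin{proof}[Proof of Theorem \ref{thm:torus}]
Let $\lambda$ be the equivariant parameter. Lift the $a_i$ to a basis of $H^*_{\mathbb C^*}(X;\Q)$ over $\Q[\lambda]$. Let $C_i$ be the matrix of big equivariant quantum multiplication by $a_i$. Its entries lie in $\Q[\lambda][[Q,t]]$, and setting $\lambda=0$ recovers the ordinary product. Write $\partial_i=\partial/\partial t_i$.

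We use the following result of \cite[Section 3]{Iri17}. There is a matrix $S(z)=S_0+zS_1+\cdots$ over $\Q[\lambda,z][[Q,t]]$ such that the shift operator $S(z)e^{-z\partial_\lambda}$ commutes with every $z\partial_i+C_i$. Its composite with the shift operator of the inverse action is a monomial in $Q$. The commutation relation reads
\[
z\,\partial_iS+C_i(\lambda)S=S\,C_i(\lambda-z).
\]
In orders $0$ and $1$ in $z$ it gives
\begin{equation}\label{eq:shift}
[C_i,S_0]=0,\qquad \partial_iS_0+[C_i,S_1]+S_0\,\partial_\lambda C_i=0 .
\end{equation}

Let $\mathbb K$ be an algebraic closure of the fraction field of $\Q[[Q,t]]$. The derivations $\partial_i$ extend to $\mathbb K$. We work in the field of Puiseux series in $\lambda$ over $\mathbb K$, and write $\operatorname{ord}$ for the order in $\lambda$. At $Q=t=0$ the equivariant algebra is semisimple over $\Q(\lambda)$, by localization to the isolated fixed points. So the equivariant discriminant is nonzero, and the algebra has $r$ distinct characters $\chi_1,\dots,\chi_r$. The eigenvalues $\xi_{li}=\chi_l(a_i)$ are integral over $\mathbb K[[\lambda]]$, so they have order at least $0$.

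By the first equation in \eqref{eq:shift}, $S_0$ is multiplication by an element $\sum s_ia_i$ with $s_i\in\mathbb K[[\lambda]]$. It is invertible over $\mathbb K[[\lambda]]$, so its eigenvalues $\sigma_l=\sum_is_i\xi_{li}$ have order $0$. Take diagonal entries of the second equation in \eqref{eq:shift} with respect to a common eigenbasis. This gives
\[
\partial_\lambda\xi_{li}=-\partial_i\sigma_l/\sigma_l .
\]

For $l\ne l'$, let $m=\min_i\operatorname{ord}(\xi_{li}-\xi_{l'i})<\infty$. Then $\operatorname{ord}(\sigma_l-\sigma_{l'})\ge m$. By the last equation, $\partial_\lambda(\xi_{li}-\xi_{l'i})$ has order at least $m$ for every $i$. If $m>0$, however, this derivative has order $m-1$ for some $i$. Hence $m=0$. The $r$ characters therefore remain distinct at $\lambda=0$, which means that $\DD(t)\ne0$.
\end{proof}

The K\"ahler forms on a given variety form a convex set, so they all have the same Gromov--Witten invariants. Corollary \ref{cor} now follows from Theorems \ref{main} and \ref{thm:torus}.

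\end{document}
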